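\documentclass[11pt]{amsart}
\usepackage{times,amssymb,amsmath,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\BHH}{{\mathbf H}^{n+1}}
\newcommand{\BR}{\mathbf R}
\newcommand{\PI}{\partial_{\infty}}
\newcommand{\ldim}{\underline{\dim}\,}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Boundaries of CMC Foliations]{Asymptotic Boundaries of Constant Mean Curvature Foliations in Hyperbolic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed set at infinity of $\BHH$ has a foliation near infinity by convex hypersurfaces of constant mean curvature $H<1$ if and only if its lower dimension exceeds $(n-2)/2$. No regularity or group invariance is assumed, and in ${\mathbf H}^3$ and ${\mathbf H}^4$ the word convex can be omitted. We also show that a closed minimal hypersurface of the sphere at infinity spans a constant mean curvature foliation of all of $\BHH$ if and only if the cone over it is area minimizing.
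\end{abstract}

\maketitle

\section{Introduction}

Which subsets of the sphere at infinity $S^n$ of $\BHH$ are spanned by a foliation with constant mean curvature (CMC) leaves? The known answers are sufficient conditions. This paper gives conditions that are both necessary and sufficient: for foliations of the whole space when the boundary is a minimal hypersurface of $S^n$, and for foliations near infinity when the boundary is an arbitrary closed set.

Anderson solved the asymptotic Plateau problem for area minimizing hypersurfaces in \cite{An}, and Tonegawa \cite{To} and Alencar and Rosenberg \cite{AR} solved it for every mean curvature $|H|<1$. For star shaped boundaries the solution is unique, by work of Hardt and Lin \cite{HL} and of Guan and Spruck \cite{GS}. Over mean convex domains of $\BR^n$, Nelli and Spruck \cite{NS} found solutions that are graphs.

Chopp and Velling \cite{CV} tested numerically whether the solutions form a foliation as $H$ varies, and asked how far the hypotheses on the boundary can be relaxed. Coskunuzer \cite{Co2} proved that they do for star shaped $C^{1,1}$ boundaries, and for $C^{2,\alpha}$ boundaries whose solutions are unique for all $H$. He left the mean convex case open. Theorem \ref{meanconvex} below shows that the graphs of Nelli and Spruck do form a foliation, and proves the same for mean convex domains of the round sphere. This leads to our first criterion.

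\vspace{0.3cm}

\noindent \textbf{Theorem \ref{cone}.} A closed embedded minimal hypersurface $\Gamma\subset S^n$ spans a CMC foliation of $\BHH$ if and only if the cone over $\Gamma$ is area minimizing in $\BR^{n+1}$. In that case the leaf with $H=0$ is the cone, and all other leaves are smooth.

\vspace{0.3cm}

In particular, for each $n\geq 7$ there is a CMC foliation of $\BHH$ whose boundary is $S^3\times S^{n-4}$ instead of a sphere.

For a general boundary there is no foliation of the whole space \cite{Co2}, \cite{HW}, so one asks for a foliation near infinity. Mazzeo and Pacard \cite{MP} constructed such foliations in conformally compact manifolds. Their leaves have $H<1$ when the conformal boundary has negative Yamabe constant. For convex cocompact quotients of $\BHH$, this means that the limit set has dimension greater than $(n-2)/2$, by Schoen and Yau \cite{SY} and Nayatani \cite{Na}. For quasi-Fuchsian manifolds, Quinn \cite{Qu} and Choudhury, Mazzoli and Seppi \cite{CMS} gave another construction, using Epstein surfaces. These results all use a compact quotient at infinity. Our main theorem treats arbitrary closed sets. The deciding quantity is then the lower (Assouad) dimension $\ldim$, which measures a set at its thinnest place and scale.

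\vspace{0.3cm}

\noindent \textbf{Theorem \ref{main}.} Let $\Lambda\subsetneq S^n$ be a closed set with at least two points. The following are equivalent.
\begin{enumerate}
\item $\ldim\Lambda>(n-2)/2$.
\item $\Lambda$ is the ideal boundary of a smooth convex region whose mean curvature is bounded above by a constant less than $1$.
\item $\Lambda$ has a CMC foliation near infinity with convex leaves.
\end{enumerate}
If $n\leq 3$, they are also equivalent to:
\begin{enumerate}
\item[(4)] $\Lambda$ has a CMC foliation near infinity.
\end{enumerate}

\vspace{0.3cm}

The proof is quantitative, and it has two further consequences. For $n\le3$ there is one constant $H_n<1$ above which every connected domain at infinity is spanned by a unique solution, and these solutions foliate (Theorem \ref{universal}). In all dimensions, the asymptotic boundary of a proper hypersurface with mean curvature at most $H<1$ in absolute value has Hausdorff dimension at least
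\begin{equation}\label{dH}
d(H)=\frac{n-2+n\sqrt{1-H^2}}{2},
\end{equation}
and we determine which closed sets contain such a boundary (Theorem \ref{carry}). We do not settle Thurston's conjecture on almost Fuchsian manifolds.

Section 2 collects definitions and known results. Section 3 treats mean convex and minimal boundaries, and Section 4 treats general closed sets. These two sections are independent. Section 5 contains remarks on Kleinian groups and on what remains open.

\section{Preliminaries}

Throughout, $n\geq2$. For $K\subset\BHH$, we write $\overline K$ for the closure in $\BHH\cup S^n$, and $\PI K=\overline K\cap S^n$. Points of the upper half space model are written $(x,t)$ with $x\in\BR^n$ and $t>0$. The balls $B(x,r)$ are closed. Mean curvature is the average of the principal curvatures, and it is positive on the boundary of a ball.

\begin{defn}
A \emph{smooth region} is a nonempty closed set $K\subsetneq\BHH$ that is a smooth codimension-$0$ submanifold with boundary. It is a \emph{smooth $H$-region} if $\partial K$ has constant mean curvature $H$. A \emph{minimizing $H$-region} is a set that minimizes $\mathrm{Area}(\partial K)-nH\,\mathrm{Vol}(K)$ under compactly supported changes. We take the representative that is the closure of its interior and whose boundary is the support of its perimeter measure. An \emph{$H$-region} is one of either kind. It \emph{spans} an open set $D\subset S^n$ if $\PI K=\overline D$ and $\overline K$ is a neighborhood of $D$.
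\end{defn}

\begin{defn}
Let $\Gamma\subset S^n$ be a closed connected hypersurface with sides $\Omega^\pm$. We say that $\Gamma$ \emph{spans a CMC foliation of $\BHH$} if there is an increasing family of minimizing $H$-regions $K_H$, $-1<H<1$, that span $\Omega^-$ and whose boundaries partition $\BHH$.

A closed set $\Lambda\subset S^n$ \emph{has a CMC foliation near infinity} if there is an increasing family of smooth $H$-regions $K_H$, $0\le H_0\leq H<1$, with $\PI K_H=\Lambda$, whose boundaries partition $\BHH-\inte K_{H_0}$. The leaves are \emph{convex} if the sets $K_H$ are convex.
\end{defn}

The first notion allows singular leaves, as in \cite{Co2}. In both cases the definition gives
\begin{equation}\label{nested}
K_H=\bigcap_{H'>H}K_{H'},\qquad \inte K_H=\bigcup_{H'<H}K_{H'},
\end{equation}
where the second identity requires $H>H_0$ for a foliation near infinity.

\begin{lem}[Maximum Principle]\label{max}
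Let $K\subset K'$, where each set is a smooth region or a minimizing region. Suppose that their boundaries meet at a point $p$ near which one of them is smooth. Then at $p$ the mean curvature of $\partial K$ is at least that of $\partial K'$.
\end{lem}

This statement is local and standard. A minimizing boundary whose tangent cone lies in a half space is regular at that point, so the smooth comparison applies.

For a round ball $B\subset S^n$, let $P_H(B)$ be the $H$-region with umbilic boundary that spans $B$.

\begin{lem}[\cite{To}, \cite{AR}, \cite{Co1}]\label{exist}
Let $\Gamma$ be a smooth closed connected hypersurface in $S^n$, and let $|H|<1$. Then some minimizing $H$-region spans $\Omega^-$. Every $H$-region $K$ spanning $\Omega^-$ satisfies $P_H(B)\subset K\subset P_H(B')$ for all round balls $B\subset\Omega^-\subset B'$.
\end{lem}

\begin{lem}[\cite{HS}]\label{HS}
Let $C\subset\BR^{n+1}$ be an area minimizing hypercone that is smooth away from $0$. Then each component of $\BR^{n+1}-C$ contains a smooth minimal hypersurface, properly embedded in $\BR^{n+1}$, that meets each ray of the component once and transversally.
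\end{lem}

We now define the lower dimension. The Hausdorff content $\mathcal H^s_\infty(E)$ is the infimum of $\sum r_i^s$ over covers of $E$ by balls of radii $r_i>0$.

\begin{defn}
Let $\Lambda\subset S^n$ be closed with at least two points. Then $\ldim\Lambda$ is the supremum of those $s\ge0$ for which there is $c>0$ with
\begin{equation}\label{thick}
\mathcal H^s_\infty(\Lambda\cap B(\xi,r))\geq c\,r^s
\end{equation}
in the spherical metric, for all $\xi\in\Lambda$ and $0<r\leq1$. We call $\Lambda$ \emph{$(s,c)$-thick} if, in every upper half space model with $\infty\in\Lambda$, (\ref{thick}) holds in the Euclidean metric for all $\xi\in\Lambda\cap\BR^n$ and all $r>0$.
\end{defn}

This agrees with the usual definition of $\ldim$ by covering numbers \cite{KLV}. Every continuum is $(1,\frac12)$-thick, since it meets each sphere that separates $\xi$ from $\infty$.

\begin{lem}\label{models}
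Let $s>0$. The spherical inequality (\ref{thick}) holds for some $c$ if and only if $\Lambda$ is $(s,c')$-thick for some $c'$.
\end{lem}

\begin{proof}
Assume the spherical inequality. Up to a similarity, each model comes from stereographic projection from a point $\eta\in\Lambda$. On $B(\xi,(1+|\xi|)/2)$ the two metrics are proportional up to a bounded factor. This gives the Euclidean inequality for $r\leq A(1+|\xi|)$, for any fixed $A$.

Next, $\Lambda$ meets every spherical annulus about $\eta$ with radii $\theta\varrho$ and $\varrho\le1$, where $\theta=c^{1/s}/2$. So if $A$ is large and $r>A(1+|\xi|)$, there is $\xi'\in\Lambda$ with $\theta r/100\leq|\xi'|\leq r/10$. Apply the first case to $B(\xi',|\xi'|/2)\subset B(\xi,r)$.

For the converse, use the projections from two different points of $\Lambda$.
\end{proof}

\section{CMC Foliation for Mean Convex and Minimal Boundaries}

In this section we foliate the region over a mean convex domain by CMC graphs. We then decide when the two regions that belong to a minimal hypersurface fill $\BHH$.

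Let $(X,\rho(z))$ be either $(\BR^n,z)$ or $(S^n,\sinh z)$. The hyperbolic metric is $\rho(z)^{-2}(g_X+dz^2)$ on $X\times(0,\infty)$. In the second case, $(y,z)$ is the point $e^{-z}y$ of the ball model, and the center $o$ is at $z=\infty$. With $W=\sqrt{1+|\nabla u|^2}$, the boundary of $\{z\geq u(y)\}$ has mean curvature $H$ exactly when
\begin{equation}\label{graph}
\dv\frac{\nabla u}{W}=nF,\qquad F=F(u,W,H)=\frac{H-\rho'(u)/W}{\rho(u)}.
\end{equation}
Subsolutions satisfy (\ref{graph}) with $\geq$. We have $\partial_uF=(1/W-H\rho')/\rho^2$, so the equation is monotone in $u$ under the gradient bound
\begin{equation}\label{grad}
1/W\geq H\rho'(u).
\end{equation}
For $X=\BR^n$ this bound is familiar from \cite{NS} and \cite{GSS}, and we adapt their method.

\begin{lem}\label{graphs}
Let $\Omega\subsetneq X$ be a bounded smooth domain whose boundary has nonnegative mean curvature, and let $0<H<1$. Then (\ref{graph}) has a positive solution $u_H\in C^\infty(\Omega)\cap C(\overline\Omega)$ that vanishes on $\partial\Omega$ and satisfies (\ref{grad}).
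\end{lem}

\begin{proof}
Fix $0<\epsilon<H/2$. For $0\leq\lambda\leq1$, consider
\begin{equation}\label{homotopy}
\dv\frac{\nabla v}{W}=\lambda nF(\epsilon+\lambda v^+,W,H),\qquad v|_{\partial\Omega}=0,\qquad W=\sqrt{1+|\nabla v|^2}.
\end{equation}
For $\lambda=0$ the only solution is $v=0$. Let $v$ be a solution with $\lambda>0$. Since $F<0$ at critical points, $v\geq0$. So $v$ is smooth on $\overline\Omega$, and $u=\epsilon+\lambda v$ solves (\ref{graph}) for the base metric $\lambda^2g_X$. We estimate $W$ using this base metric.

The metric $g=\rho^{-2}(\lambda^2g_X+dz^2)$ has $\Ric\geq-ng$ and $\Ric(\partial_z)=-n\partial_z$. The function $V=\rho'/\rho$ satisfies $\nabla V=-\partial_z$ and $\nabla^2V=Vg$. On the graph, let $N$ be the downward unit normal and $A$ the shape operator, and put $\phi=\langle\nabla V,N\rangle=1/(\rho W)$. The Codazzi equation gives
$$\Delta V=nV-nH\phi,\qquad \Delta\phi=nHV-(|A|^2+\Ric(N,N)+n)\phi.$$
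Hence $Y=\phi-HV$ satisfies
$$\Delta Y=-(|A|^2-nH^2+\Ric(N,N)+n)\phi\leq0,$$
and its minimum is attained at a point of $\partial\Omega$.

At that point let $e$ be the inner unit normal, so that $u_e\geq0$. Mean convexity and (\ref{graph}) give $u_{ee}/W^3\geq nF$. Therefore
$$0\leq Y_e=\frac{u_e}{\rho}\Big(F-\frac{u_{ee}}{W^3}\Big)\leq-(n-1)\frac{u_eF}{\rho}.$$
If $u_e>0$ this gives $F\leq0$, and if $u_e=0$ then $F<0$ directly. So $1/W\geq H/\rho'(\epsilon)$ at the minimum. It follows that $Y\geq0$ when $X=\BR^n$, and $Y\geq-\tanh\epsilon$ when $X=S^n$. In both cases $Y\geq-\epsilon V$, that is,
\begin{equation}\label{approx}
1/W\geq(H-\epsilon)\rho'(u)\geq H/2.
\end{equation}
This bounds $v$ in $C^1$ independently of $\lambda$. The Leray--Schauder theory \cite[Chapters 11 and 13]{GT} now solves (\ref{homotopy}) for $\lambda=1$.

The resulting solutions $u$ are uniformly Lipschitz as $\epsilon\to0$. On a small ball $B(y_0,r)\subset\Omega$, the functions $\eta(r^2-\dist(y_0,\cdot)^2)$ are strict subsolutions for all $0<\eta\leq\eta_0(H,r)$. Increasing $\eta$ from $0$ shows that they lie below $u$. So a subsequence converges, smoothly in the interior, to a positive solution with zero boundary values. In the limit, (\ref{approx}) becomes (\ref{grad}).
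\end{proof}

\begin{thm}\label{meanconvex}
The function $u_H$ is unique. It is continuous and strictly decreasing in $H$. The graphs of $u_H$, $0<H<1$, foliate $\{(y,z):y\in\Omega,\ 0<z<u_0(y)\}$, where $u_0=\lim_{H\to0}u_H\le\infty$.
\end{thm}

\begin{proof}
Let $u_1,u_2$ be as in Lemma \ref{graphs}, for $H_1\geq H_2$. By (\ref{grad}), for every $a\geq0$ the function $u_1-a$ is a subsolution for $H_2$ where it is positive. It is a strict subsolution if $H_1>H_2$. If $a=\max(u_1-u_2)$ were positive, the strong maximum principle would give $u_1-a\equiv u_2$, contrary to the boundary values. So $u_1\leq u_2$, with strict inequality in $\Omega$ if $H_1>H_2$.

This proves uniqueness and monotonicity. Continuity follows from uniqueness and interior estimates. Finally, (\ref{grad}) gives $u_H\to0$ as $H\to1$.
\end{proof}

For $X=\BR^n$ these are the graphs of \cite{NS}. Indeed, their solution $u$ is $C^2$ on $\overline\Omega$ with nonzero gradient on $\partial\Omega$. So $\{u=\epsilon\}$ has mean curvature at least $-o(1)$, and the estimate above, applied on $\{u\geq\epsilon\}$, gives $Y\geq-o(1)$. Thus $u$ satisfies (\ref{grad}).

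Next we compare a single $H$-region with a foliation.

\begin{lem}\label{compare}
Let $\Gamma$ be smooth. Let $\{K_H\}_{|H|<1}$ be an increasing family of sets, each the closure of its interior, whose boundaries partition $\BHH$. Suppose that $K_H$ is an $H$-region spanning $\Omega^-$ for each $H\neq0$. If $K\neq K_H$ is an $H$-region spanning $\Omega^-$, then $\partial K$ meets some $\partial K_{H'}$ with either $H'>H$ and $K\subset K_{H'}$, or $H'<H$ and $K_{H'}\subset K$.
\end{lem}

\begin{proof}
Let $h$ be the function equal to $H'$ on $\partial K_{H'}$. It is continuous by (\ref{nested}).

We claim that $K-K_{H'}$ is bounded whenever $H'>H$ and $H'\neq0$. A divergent sequence $(x_j,t_j)$ in this set can accumulate only on $\Gamma$. Take $\infty\notin\Gamma$, and let $\sigma_j$ be the signed distance from $x_j$ to $\Gamma$, positive in $\Omega^+$. Apply Lemma \ref{exist} to the balls of a fixed radius tangent to $\Gamma$ at the point nearest to $x_j$. We get
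$$\frac{H'}{\sqrt{1-H'^2}}\leq\liminf\frac{\sigma_j}{t_j}\leq\limsup\frac{\sigma_j}{t_j}\leq\frac{H}{\sqrt{1-H^2}},$$
which is impossible.

So if $K\not\subset K_H$, then $h$ attains a maximum $H'>H$ on $K$, and the first alternative holds. If $K_H\not\subset K$, the same argument for the complements gives the second.
\end{proof}

The next theorem has an analogue for self-expanders of mean curvature flow \cite{Di}.

\begin{thm}\label{cone}
A closed embedded minimal hypersurface $\Gamma\subset S^n$ spans a CMC foliation of $\BHH$ if and only if the cone $C$ over $\Gamma$ is area minimizing in $\BR^{n+1}$. In that case the leaf with $H=0$ is the cone, and all other leaves are smooth.
\end{thm}

\begin{proof}
The hypersurface $\Gamma$ is connected by Frankel's theorem, and both of its sides are mean convex. Let $u^\pm_H$ be the solutions over $\Omega^\pm$. For $H>0$, let $K_H$ be the complement of $\{z<u_H^+\}$. For $H<0$, let $K_H=\{z\leq u^-_{|H|}\}$. These are smooth $H$-regions spanning $\Omega^-$. Let $K_0$ be the solid cone over $\overline{\Omega^-}$ in the ball model.

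\medskip
\noindent{\bf Step 1:} If $C$ is minimizing, the boundaries $\partial K_H$ partition $\BHH$.
\medskip

By Theorem \ref{meanconvex}, we must show that $u_0^\pm\equiv\infty$. The hypersurface of Lemma \ref{HS} over $\Omega^\pm$ is a graph $z=w(y)$ with $w\to-\infty$ at $\Gamma$. It is minimal in the Euclidean metric, so $\dv(\nabla w/W)=-n/W$. Hence $w+a$ is a strict subsolution of (\ref{graph}) wherever it is positive and $e^{-w-a}/W>H$.

Fix $a$. The set $\{w+a\geq0\}$ is compact. So for small $H$, all the functions $w+a'$ with $a'\leq a$ are strict subsolutions where they are positive. Increasing $a'$ from $-\infty$ gives $u^\pm_H\geq w+a$. Since $a$ is arbitrary, $u_0^\pm\equiv\infty$.

\medskip
\noindent{\bf Step 2:} If $C$ is minimizing, every minimizing $H$-region $K$ spanning $\Omega^-$ equals $K_H$.
\medskip

Suppose not. Lemma \ref{compare} gives a leaf that touches $\partial K$. By Lemma \ref{max}, the leaf is singular at every point of contact. So it is the cone, and the only point of contact is $o$. Exchanging the sides if necessary, we may assume that $H>0$, $K_0-\{o\}\subset\inte K$ and $o\in\partial K$.

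Let $E\subset\BR^{n+1}$ be the closed set inside the cone over $\Omega^-$ that is bounded by the hypersurface of Lemma \ref{HS}. Fix $q\in\partial E$, and put $E_\sigma=\lambda(E-\sigma q)$ for $0\leq\sigma\leq1$. Let $B$ be the Euclidean ball of radius $H/2$ about $o$. Then $E_0\cap B\subset\inte K$ and $o\in E_1$. If $\lambda$ is small, then $E_\sigma\cap\partial B\subset\inte K$ for all $\sigma$.

So some $\partial E_\sigma$ touches $\partial K$ from inside at an interior point $x$ of $B$. A Euclidean minimal hypersurface with Euclidean unit normal $\nu$ has hyperbolic mean curvature $x\cdot\nu$. This is at most $H/2$, which contradicts Lemma \ref{max}.

Minimizers exist by Lemma \ref{exist}. Hence each $K_H$ is minimizing, and $\Gamma$ spans a CMC foliation.

\medskip
\noindent{\bf Step 3:} If $\Gamma$ spans a CMC foliation $\{K'_H\}$, then $C$ is minimizing.
\medskip

For $H\neq0$ the region $K_H$ is smooth, so Lemmas \ref{compare} and \ref{max} give $K_H=K'_H$. By (\ref{nested}), $\inte K'_0\subset K_0\subset K'_0$. Hence $K_0=K'_0$ minimizes hyperbolic area. Its tangent cone at $o$ then minimizes Euclidean area, and the boundary of this cone is $C$.
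\end{proof}

By \cite{Si}, for $n\leq6$ the equator is therefore the only minimal hypersurface that spans a CMC foliation. By \cite{BDG} and \cite{Law}, the minimal $S^3\times S^{n-4}$ spans one for every $n\geq7$.

\section{CMC Foliation for General Boundaries}

In this section we prove the main theorem. The first two lemmas are used to show that the dimension condition is necessary. The next two are used to construct the foliation.

Recall $d(H)$ from (\ref{dH}), and note that $d(H)>(n-2)/2$. For $Z\subset\BHH$ and $\tau\geq0$, put $Z_\tau=\{y\in\BR^n:(y,\tau)\in\overline Z\}$.

\begin{lem}\label{cover}
Let $0\leq H<1$ and $0<s<d(H)$. There are $M\geq1\geq c>0$, depending only on $n,s,H$, with the following property. Let $Z$ be a properly immersed hypersurface without boundary whose mean curvature is at most $H$ in absolute value, or a smooth region with such a boundary. If $(x,t)\in Z$ and $0\leq\tau<t$, then every cover of $Z_\tau\cap B(x,Mt)$ by balls of positive radii $r_i\geq\tau$ has $\sum r_i^s\geq ct^s$. In particular, this set is not empty.
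\end{lem}

\begin{proof}
Choose $s_1$ with $\max\{s,(n-2)/2\}<s_1<d(H)$. The polynomial
$$(1+s_1)\beta^2-nH\beta+(n-1-s_1)$$
has discriminant $(2s_1+2-n)^2-n^2(1-H^2)<0$. So there is $D_*>0$ such that
\begin{equation}\label{beta}
(n-1+\beta^2)\tanh D>s(1-\beta^2)+nH|\beta|\qquad\text{for } D\geq D_*,\ |\beta|\leq1.
\end{equation}
Let $D$ be the distance to a hyperbolic half space. Outside the half space, its Hessian is $\tanh D\,(g-dD^2)$. On our hypersurface, with $\beta=\langle\nabla D,N\rangle$, we get
$$\Delta e^{-sD}\leq se^{-sD}\big[s(1-\beta^2)+nH|\beta|-(n-1+\beta^2)\tanh D\big].$$
This is negative for $D\geq D_*$. The ambient Laplacian $se^{-sD}(s-n\tanh D)$ is also negative there, by (\ref{beta}) with $\beta=0$.

Normalize so that $p=(x,t)=(0,1)$, and let $y_i$ be the centers of the balls. Finitely many of the open balls of radii $2r_i$ cover the compact set $Z_\tau\cap B(0,M)$. For these, let $Q_i$ be the Euclidean half ball of radius $3r_i$ about $(y_i,0)$. Let $Q_0$ be the exterior of the half ball of radius $M$ about the origin. Put
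$$\varphi=\sum_{i\geq0}e^{s(D_*-\dist(\cdot,Q_i))},\qquad\text{so that}\qquad\varphi(p)\leq e^{sD_*}\Big(M^{-s}+3^s\sum r_i^s\Big).$$

Suppose that $\varphi(p)<1$. The part of $Z$ at height at least $\tau$ on which $\varphi\leq\varphi(p)$ avoids all the $Q_i$. So it is compact and has no point at height $\tau$. Thus $\varphi|_Z$ has a local minimum with value less than $1$. At that point all the distances exceed $D_*$, which contradicts the signs of the Laplacians.

Hence $\varphi(p)\geq1$. Taking $M^s=2e^{sD_*}$ proves the lemma.
\end{proof}

\begin{lem}\label{connected}
If $\{K_H\}_{H\geq H_0}$ is a CMC foliation near infinity, then $\overline{K}_{H_0}$ is connected.
\end{lem}

\begin{proof}
Suppose that $\overline K_{H_0}=A\sqcup B$, with $A$ and $B$ compact and nonempty. Call $H$ \emph{split} if $\overline K_H=A_H\sqcup B_H$ with compact sets $A_H\supset A$ and $B_H\supset B$. Then $A_H\cap S^n=A\cap S^n$, and likewise for $B$. A splitting is unique, because two different ones would produce a compact smooth $H$-region, which Lemma \ref{cover} excludes. So the split values form an interval on which $A_H$ and $B_H$ increase.

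Let $H_1$ be the supremum of this interval. The interiors of the $K_H$ exhaust $\BHH$, so some $K_H$ contains a path from $A$ to $B$. Thus $H_1<1$. By (\ref{nested}) and compactness, all values slightly above a split value are split. Hence $H_1$ is not split, and $H_1>H_0$.

Let $A'=\bigcup_{H<H_1}A_H\cap\BHH$, and define $B'$ in the same way. These are disjoint open sets whose union is $\inte K_{H_1}$. Their closures in $\BHH$ are disjoint, since $K_{H_1}$ is a manifold with boundary. Now apply Lemma \ref{cover} to the regions $A_H\cap\BHH$, with the constants for $H_1$. In every model, each $(x,t)\in A'$ has $\dist(x,A\cap\BR^n)\leq Mt$. So $\PI A'\subset A$, and likewise $\PI B'\subset B$. Then $\overline{A'}$ and $\overline{B'}$ split $H_1$, a contradiction.
\end{proof}

For the construction, fix a model with $\infty\in\Lambda$. Let $\Omega=S^n-\Lambda\subset\BR^n$ and $\delta(y)=\dist(y,\Lambda)$. We first show that the Loewner--Nirenberg metric of $\Omega$ has bounded geometry. The argument uses potentials as in \cite{BP} and \cite{Lab}. For $n=2$ the estimate goes back to \cite{BeP}.

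\begin{lem}\label{LN}
Let $\Lambda$ be $(s,c)$-thick with $s>(n-2)/2$. Then there is a smooth function $\psi$ on $\Omega$ with
$$|\nabla\psi|^2-\tfrac2n\psi\Delta\psi=1,\qquad\psi\geq\delta/2,\qquad|\nabla^k\psi|\leq C_k\delta^{1-k}\quad(k\geq0),$$
where $C_k$ depends only on $k,n,s,c$.
\end{lem}

\begin{proof}
For $n=2$, let $\psi^{-2}|dy|^2$ be the Poincar\'e metric of $\Omega$. For $n\geq3$, the equation for $u=\psi^{-(n-2)/2}$ is
$$\Delta u=au^p,\qquad a=\frac{n(n-2)}4,\quad p=\frac{n+2}{n-2}.$$
Let $u$ be the decreasing limit of the solutions of \cite{LN} with infinite boundary values on a smooth bounded exhaustion of $\Omega$. It lies above every subsolution on $\Omega$.

In both cases, comparison with balls gives $\psi\geq\delta/2$. It remains to prove $\psi\leq C\delta$, since interior estimates then give the rest. By scaling, we may consider a point $y$ with $\delta(y)=|y|=1$ and $0\in\Lambda$.

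If $n=2$, thickness gives $b\in\Lambda$ with $c^{1/s}/2\leq|b|\leq1$. Comparison with the Poincar\'e metric of $\BR^2-\{0,b\}$ bounds $\psi(y)$.

Let $n\geq3$. By Frostman's lemma, $\Lambda\cap B(0,1)$ carries a measure $\mu$ of mass at least $c'>0$ with $\mu(B(\cdot,r))\leq r^s$. Let $G$ be the Green function of $-\Delta$ on $\BR^n$, and put
$$U=G*\mu=c_n\int_0^\infty\mu(B(\cdot,r))\,r^{1-n}\,dr.$$
We have $\|\mu(B(\cdot,r))\|_{L^p}^p\leq C\min\{r,1\}^{s(p-1)}r^n$. So Minkowski's inequality gives
$$\|U\|_{L^p}\leq C\int_0^\infty\min\{r,1\}^{\frac{4s}{n+2}}\;r^{-\frac{2(n-2)}{n+2}}\,\frac{dr}r,$$
which is finite because $s>(n-2)/2$.

For $\sigma>0$, the function $\underline u=\sigma U-a\sigma^pG*U^p$ satisfies $\Delta\underline u=a\sigma^pU^p\geq a(\underline u^+)^p$ in $\Omega$. Hence $u\geq\underline u$. Now $U(y)$ is bounded below. Also $(G*U^p)(y)$ is bounded above, since $U\leq C$ on $B(y,\frac12)$ and $\|U\|_{L^p}\leq C$. A small fixed $\sigma$ therefore gives a positive lower bound for $u(y)$.
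\end{proof}

The leaves will be envelopes of horospheres, as introduced by Epstein \cite{Ep}. Call a smooth function $w$ on $\Omega$ \emph{small} if
$$0<w\leq\delta/100,\qquad|\nabla w|\leq1/100,\qquad|\nabla^2w|\leq1/(100\,\delta).$$
Let $K(w)$ be the complement in $\BHH$ of the open horoballs of Euclidean radius $w(y)$ based at the points $y\in\Omega$.

\begin{lem}\label{envelope}
If $w$ is small, then $K(w)$ is a smooth convex region with $\PI K(w)=\Lambda$. Its boundary is diffeomorphic to $\Omega$, and its principal curvatures are the eigenvalues of
$$(I-T_w)(I+T_w)^{-1},\qquad T_w=|\nabla w|^2I-2w\nabla^2w.$$
\end{lem}

\begin{proof}
Extend $w$ by zero to $\BR^n$. For $(x,t)\in\BHH$, put
$$\Phi(y)=|x-y|^2+t^2-2tw(y),\qquad m(x,t)=\min_{\BR^n}\Phi.$$
Then $K(w)=\{m\geq0\}$. If $\Phi(y)\leq0$, then $|x-y|\leq w(y)$ and $t\leq2w(y)$. So $y$ is in the interior of $B(x,\delta(x)/2)$ and $t\leq\delta(x)/49$. It follows that $\nabla^2\Phi>0$ on that ball.

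Thus near $\{m=0\}$ the minimum point $y$ is unique and nondegenerate, and $m$ is smooth there. On $\{m=0\}$ its gradient is $2(x-y,t-w(y))\neq0$. This level set consists of the points for which $\Phi$ and $\nabla\Phi$ have a common zero. It is therefore parametrized by
$$t=\frac{2w}{1+|\nabla w|^2},\qquad x=y-t\nabla w,\qquad y\in\Omega.$$

The outward Euclidean normal is $\nu=(y-x,w-t)/w$. The linear map $\pi(a,b)=a+b\nabla w$ is injective on the tangent space. Differentiating in $y$ gives
$$\pi\circ d(x,t)=I-t\nabla^2w,\qquad\pi\circ d\nu=(t/w)\nabla^2w.$$
So an eigenvalue $\lambda$ of $\nabla^2w$ gives the Euclidean principal curvature $\kappa_e=t\lambda/(w(1-t\lambda))$. The hyperbolic one is
$$t\kappa_e-\nu_{n+1}=\frac{1-|\nabla w|^2+2w\lambda}{1+|\nabla w|^2-2w\lambda}>0.$$

We also have
\begin{equation}\label{sandwich}
\{t>\delta(x)/49\}\subset K(w)\subset\{t\geq2w(x)\},
\end{equation}
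which gives $\PI K(w)=\Lambda$. A removed horoball that meets the vertical line over $x$ has its center at height less than $2w(x)$. So $K(w)$ contains the upward ray from each of its points, and it is connected by (\ref{sandwich}). A closed, connected, locally convex set is convex.
\end{proof}

We can now prove the main result. Step 1 follows the implicit function approach of \cite{MP}, \cite{Qu} and \cite{CMS}, with Lemma \ref{LN} in place of compactness.

\begin{thm}\label{main}
Let $\Lambda\subsetneq S^n$ be a closed set with at least two points. The following are equivalent.
\begin{enumerate}
\item $\ldim\Lambda>(n-2)/2$.
\item $\Lambda=\PI K$ for a smooth convex region $K$ whose mean curvature is bounded above by a constant less than $1$.
\item $\Lambda$ has a CMC foliation near infinity with convex leaves.
\end{enumerate}
If $n\leq 3$, they are also equivalent to:
\begin{enumerate}
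\item[(4)] $\Lambda$ has a CMC foliation near infinity.
\end{enumerate}
If $\Lambda$ is $(s,c)$-thick with $s>(n-2)/2$, then the foliation in (3) can be taken smooth, with $H_0$ depending only on $n,s,c$.
\end{thm}

\begin{proof}
Clearly (3) implies (2) and (4).

\medskip
\noindent{\bf Step 1:} (1) implies (3).
\medskip

By Lemma \ref{models}, $\Lambda$ is $(s,c)$-thick for some $s>(n-2)/2$. All constants in this step depend only on $n,s,c$. Assume that $0,\infty\in\Lambda$. Take $\psi$ from Lemma \ref{LN}, and let $g=\psi^{-2}|dy|^2$. Let $C^{k}_*$ be the Banach space of functions on $\Omega$ whose $C^{k,1/2}$ norms on the balls $B(y,\delta(y)/2)$, rescaled to unit size, are uniformly bounded.

The map $v\mapsto P(v)=T_{\psi e^v}$ from $C^2_*$ to matrix valued $C^0_*$ is smooth, with uniform bounds on the unit ball. The equation for $\psi$ gives
$$\tr P(v)=e^{2v}\big(n-2\Delta_gv+(n-2)|\nabla v|_g^2\big).$$
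For $v$ in that ball and small $\sigma>0$, the function $\sqrt\sigma\,\psi e^v$ satisfies the bounds in the definition of small. If $v$ is smooth, Lemma \ref{envelope} shows that its envelope has mean curvature
\begin{equation}\label{mc}
1-\frac{2\sigma}n\tr\big[P(I+\sigma P)^{-1}\big],\qquad P=P(v).
\end{equation}
Write $H=1-2\epsilon$ and take $\sigma=\epsilon$. We must solve
\begin{equation}\label{ift}
\tr\big[P(v)(I+\epsilon P(v))^{-1}\big]=n.
\end{equation}
The pair $(\epsilon,v)=(0,0)$ is a solution, and the linearization in $v$ there is $2(n-\Delta_g)$.

This operator is an isomorphism $C^2_*\to C^0_*$ with uniformly bounded inverse. To solve $(n-\Delta_g)v=h$, solve Dirichlet problems on an exhaustion of $\Omega$. The solutions are bounded by $\sup|h|/n$, and Schauder estimates give the bound in $C^2_*$ for their limit. For injectivity, note that $\chi=\log((1+|y|^2)/\psi)$ is a proper function on $\Omega$, bounded below, with $\Delta_g\chi$ bounded. If $v$ is bounded and $\Delta_gv=nv$, then considering the maxima of $\pm v-\eta\chi$ as $\eta\to0$ gives $v=0$.

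The implicit function theorem now gives solutions $v_\epsilon$ of (\ref{ift}) for $0\le\epsilon\leq\epsilon_0$, with $v_0=0$ and $\|\partial_\epsilon v_\epsilon\|_{C^2_*}\leq C$. They are smooth in $(\epsilon,y)$ by elliptic regularity. Put $w_\epsilon=\sqrt\epsilon\,\psi e^{v_\epsilon}$ and $K_H=K(w_\epsilon)$. After decreasing $\epsilon_0$, each $w_\epsilon$ with $\epsilon>0$ is small, and
$$\partial_\epsilon\log w_\epsilon=\frac1{2\epsilon}+\partial_\epsilon v_\epsilon>0.$$
So the $K_H$ are convex smooth $H$-regions with ideal boundary $\Lambda$, and they increase with $H$.

Let $m_\epsilon$ be the function $m$ of Lemma \ref{envelope} for $w_\epsilon$. It is continuous and nonincreasing in $\epsilon$, and $m_0=t^2>0$. At its zeros, $\partial_\epsilon m_\epsilon=-2t\,\partial_\epsilon w_\epsilon(y)<0$. Let $H_0=1-2\epsilon_0$. Then every point outside $\inte K_{H_0}$ lies on exactly one $\partial K_H$, and $H$ is a smooth function of the point with nonzero gradient.

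\medskip
\noindent{\bf Step 2:} (2) implies (1).
\medskip

Let $H<1$ bound the mean curvature, and choose $(n-2)/2<s<d(H)$. In any model with $\infty\in\Lambda$, convexity gives $(\xi,t)\in K$ for all $\xi\in\Lambda\cap\BR^n$ and $t>0$. By Lemma \ref{cover} with $\tau=0$, the set $\Lambda$ is $(s,cM^{-s})$-thick. Lemma \ref{models} gives (1).

\medskip
\noindent{\bf Step 3:} If $n\leq3$, then (4) implies (1).
\medskip

Since $n\le3$, we can choose $(n-2)/2<s<\min\{1,d(H_0)\}$. Take $M,c$ from Lemma \ref{cover}. Consider any model with $0,\infty\in\Lambda$, and any cover of $\Lambda\cap B(0,M+1)$ by balls $B(y_i,r_i)$. By scaling and Lemma \ref{models}, it suffices to bound $\sum r_i^s$ from below uniformly. We may assume that all $r_i\leq1$. Let $\mu$ be the measure on $\BR$ with a mass $r_i^s$ at each point $|y_i|$.

Let $0<\varrho<1$. By Lemma \ref{connected}, there is a point $(x,t)\in\overline K_{H_0}$ with $|x|^2+t^2=\varrho^2$. Consider the balls of the cover that meet $B(x,Mt)$. If one of them has $r_i\geq t$, put $\ell=r_i$. This always happens if $t=0$. Otherwise put $\ell=t$, and apply Lemma \ref{cover} to these balls. In both cases,
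$$\mu\big([\varrho-(M+2)\ell,\ \varrho+(M+2)\ell]\big)\geq c\,\ell^s\geq c\,\ell.$$
These intervals cover $(0,1)$. The Vitali covering lemma gives $\sum r_i^s=\mu(\BR)\geq c/(10(M+2))$.
\end{proof}

We write $K_H(\Lambda)$ for the regions built in Step 1. Let $N_R(\Lambda)$ be the closed $R$-neighborhood of the union of all geodesics with both ends in $\Lambda$.

\begin{lem}\label{canonical}
Let $\Lambda\ne S^n$ be $(s,c)$-thick with $s>(n-2)/2$. There are $R>0$ and $H_1<1$, depending only on $n,s,c$, such that for $H_1\leq H<1$:
\begin{enumerate}
\item[(a)] $N_{R+1}(\Lambda)\subset K_H(\Lambda)$;
\item[(b)] every smooth $H$-region $K$ with $\PI K\subset\Lambda$ lies in $K_H(\Lambda)$;
\item[(c)] every smooth $H$-region $K$ that contains $N_R(\Lambda)$ contains $K_H(\Lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
We keep the notation of Step 1, and put $K^\sigma=K(\sqrt\sigma\,\psi e^{v_\epsilon})$. The $\sigma$-derivative of (\ref{mc}) is $-\frac2n\tr[P(I+\sigma P)^{-2}]$. We decrease $\epsilon_0$ so that, for all $0<\epsilon,\sigma\leq\epsilon_0$, this derivative is at most $-1$, $|v_\epsilon|\leq1$, and Lemma \ref{envelope} applies to $K^\sigma$. Define
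$$f(x,t)=\sup_{y\in\Omega}\ \log\frac{2t\,w_\epsilon(y)}{|x-y|^2+t^2},\qquad\text{so that}\qquad K^\sigma=\Big\{f\leq\frac12\log\frac\epsilon\sigma\Big\}.$$
This is a supremum of negatives of Busemann functions, so it is $1$-Lipschitz. By the proof of Lemma \ref{envelope}, $f$ is smooth along $\partial K^\sigma$ for $\sigma<\epsilon_0$. There $|\nabla f|=1$, and the Hessian of $f$ is bounded because the principal curvatures are. The mean curvature of $\partial K^\sigma$ is at least $H+(\epsilon-\sigma)$ if $\sigma<\epsilon$, and at most $H-(\sigma-\epsilon)$ if $\sigma>\epsilon$.

By (\ref{sandwich}), we can fix $R$ with $K^{\epsilon_0/2}\subset N_R(\Lambda)$. By convexity, $N_0(\Lambda)\subset K^{\epsilon_0}$. So (a) holds once $\frac12\log(\epsilon_0/\epsilon)\geq R+1$.

For (b), Lemma \ref{cover} gives $\delta(x)\leq Mt$ on $K$, so $a=\sup_Kf$ is finite. Suppose that $a>0$. Let $\zeta=\log\cosh\dist(o,\cdot)$, which has bounded gradient and Hessian. For small $\eta>0$, the function $f-\eta\zeta$ attains its maximum over $K$ at a point of $\partial K$. At these points $f\to a$ as $\eta\to0$. By Lemma \ref{max}, the level set of $f-\eta\zeta$ has mean curvature at most $H$ there. But this mean curvature is at least $H+\epsilon(1-e^{-2a})-o(1)$, a contradiction. So $K\subset\{f\le0\}=K_H(\Lambda)$.

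For (c), note that $f\geq\frac12\log(2\epsilon/\epsilon_0)$ on $\BHH-\inte K$. Suppose that the infimum $a$ of $f$ on this set is negative, and minimize $f+\eta\zeta$ there. At the minimum point, the level set has mean curvature at least $H$ by Lemma \ref{max}. It is also at most $H-\epsilon(e^{-2a}-1)+o(1)$, a contradiction.
\end{proof}

By (b), $K_H(\Lambda)$ is the largest smooth $H$-region with ideal boundary in $\Lambda$. So it does not depend on the model, and it is invariant under every isometry that preserves $\Lambda$.

\begin{thm}\label{universal}
Let $n\leq3$. There is $H_n<1$ such that every continuum $\Lambda\subsetneq S^n$ with more than one point has a CMC foliation near infinity with convex leaves and $H_0=H_n$. Moreover, let $D$ be a nonempty connected open set with $\overline D\neq S^n$. Then for $H_n\leq H<1$, the only smooth $H$-region spanning $D$ is $K_H(\overline D)$.
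\end{thm}

\begin{proof}
Continua are $(1,\frac12)$-thick, and $1>(n-2)/2$. Take $R$ and $H_n=H_1$ from Lemma \ref{canonical} for these constants. This gives the first statement. The region $K_H(\overline D)$ spans $D$ because it is convex.

Let $K$ be a smooth $H$-region spanning $D$. By (b) and (c), it suffices to show that $N_R(\overline D)\subset K$. Let $\gamma:[0,1]\to D$ be an embedded arc, and put $\Lambda_\tau=\gamma([0,\tau])$. The set of $\tau\in(0,1]$ with $N_{R+1}(\Lambda_\tau)\subset K$ is closed in $(0,1]$. It contains all small $\tau$, since $\overline K$ is a neighborhood of $\gamma(0)$.

This set is also open. Let $\tau$ belong to it, and suppose that $\tau_j\to\tau$ and $p_j\in N_R(\Lambda_{\tau_j})-K$. A subsequence of $p_j$ converges to a point of $\Lambda_\tau\subset D$ or of $N_R(\Lambda_\tau)\subset\inte K$, and both are impossible. So $N_R(\Lambda_{\tau'})\subset K$ for $\tau'$ near $\tau$. Then (c) and (a) give $N_{R+1}(\Lambda_{\tau'})\subset K$.

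Hence $K$ contains the $R$-neighborhood of every geodesic with ends in $D$. Since $K$ is closed, it contains $N_R(\overline D)$.
\end{proof}

\begin{thm}\label{carry}
Let $\Sigma\subset\BHH$ be a properly immersed hypersurface without boundary whose mean curvature is at most $H<1$ in absolute value. Then for each $s<d(H)$, the set $\PI\Sigma$ contains a Cantor set of lower dimension at least $s$. In particular, $\PI\Sigma$ has Hausdorff dimension at least $d(H)$.

A closed set contains $\PI\Sigma$ for some such $\Sigma$ and some $H<1$ if and only if it has a closed subset of lower dimension greater than $(n-2)/2$.
\end{thm}

\begin{proof}
We may assume that $s>0$. Apply Lemma \ref{cover} with an exponent $s'\in(s,d(H))$. Choose $L\geq2$ so large that $c(L/10M)^{s'}\geq k:=\lceil L^s\rceil$. For $(x,t)\in\Sigma$, a maximal $(10Mt/L)$-separated subset of $\Sigma_{t/L}\cap B(x,Mt)$ then has at least $k$ points. Select $k$ of them, and repeat the process at each.

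The balls $B(x,2Mt)$ of the selected points are nested, and they are disjoint within each generation. They define a Cantor set in $\PI\Sigma$. Giving equal mass to the balls of each generation shows that this set is Ahlfors regular of dimension $\log k/\log L\geq s$. This number is both its lower dimension and its Hausdorff dimension.

The last statement follows from this and Theorem \ref{main}.
\end{proof}

The bound $d(H)$ is attained whenever it is an integer $k$. For $k=n-1$, take a hyperplane. For $(n-2)/2<k<n-1$, the tube of radius $r$ about ${\mathbf H}^{k+1}$ has mean curvature $\frac1n((k+1)\tanh r+(n-k-1)\coth r)$. Its least value $H=\frac2n\sqrt{(k+1)(n-k-1)}$ satisfies $d(H)=k$.

\section{Final Remarks}

The foliation $\{K_H(\Lambda)\}$ descends to the quotient by any discrete group that preserves $\Lambda$. For a nonelementary geometrically finite group, Fraser \cite{Fr} showed that the lower dimension of the limit set is the minimum of the critical exponent and the ranks of the cusps. So, in the infinite volume case, the quotient has a foliation near its conformal boundary by convex CMC leaves with $H<1$ exactly when the critical exponent and all cusp ranks exceed $(n-2)/2$. Without cusps, this recovers the consequence of \cite{MP} and \cite{Na} described in the introduction.

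The first statement of Theorem \ref{universal} fails for every $n\geq4$. By Theorem \ref{carry}, a smooth arc then contains the asymptotic boundary of no proper CMC hypersurface with $|H|<1$. We also make no claim that (4) implies (1) for $n\geq4$. In those dimensions, Step 3 of Theorem \ref{main} gives only $\ldim\Lambda\geq1$.

Finally, Thurston conjectured that every almost Fuchsian $3$-manifold is foliated by closed CMC surfaces. This is known near the Fuchsian locus \cite{CMS}, \cite{HLZ}. Theorem \ref{universal} confines any failure to a range $|H|\leq H_2<1$ that is independent of the manifold and of the genus. Our methods do not decide the conjecture in that range.

\end{document}
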